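\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\BE}{{\mathbb{E}}}
\newcommand{\BP}{{\mathbb{P}}}
\newcommand{\BZ}{{\mathbb{Z}}}
\newcommand{\CA}{{\mathcal{A}}}
\newcommand{\CE}{{\mathcal{E}}}
\newcommand{\CF}{{\mathcal{F}}}
\newcommand{\CG}{{\mathcal{G}}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\scost}{\operatorname{scost}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\eop}{\hfill\fbox{}\medskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{Cost one and cocycle superrigidity of Bernoulli shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Bernoulli shifts of nonamenable groups which have free sofic
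actions of cost arbitrarily close to one. We prove that every cocycle of
such a shift with values in a countable residually finite group is
cohomologous to a homomorphism. If the acting group is itself residually
finite, we deduce that the shift is orbit equivalent to a Bernoulli shift
of another countable group only when the two are conjugate.
\end{abstract}

\section{Introduction}
In \cite{Popa07}, Popa discovered that the Bernoulli shifts of certain
groups have only the obvious cocycles. A cocycle can be pictured as
follows. The elements of a countable group $\Gamma$ carry independent
labels. A shift invariant rule uses these labels to assign an element of a
second group $\Lambda$ to each oriented edge of a Cayley graph, in such a
way that the product around every cycle is trivial. One can always use a
homomorphism from $\Gamma$ to $\Lambda$, or the gradient of a function
computed from the labels by a shift invariant rule. Popa's cocycle
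superrigidity theorem says that if $\Gamma$ is infinite and has property
(T), and $\Lambda$ is countable, then every cocycle is a combination of
these two examples.

Free groups, including $\BZ$, behave very differently. Their standard
Cayley graphs have no cycles, so independent fair signs on the edges form a
cocycle, and this cocycle is not of the above form. It underlies the
well-known two-to-one factor map of Ornstein and Weiss \cite{OW}. Thus
superrigidity can fail already for a target with two elements.

Popa asked which groups have superrigid Bernoulli shifts
\cite[Section 6]{Popa08}. The conjectured answer is that these are the
nonamenable groups whose first $\ell^2$-Betti number $\beta_1^{(2)}$
vanishes, see \cite[Section 5]{Ioana} and \cite{BTD}. The conjecture is
stated for a class of targets containing all countable and all compact
metrizable groups, and for this class Peterson and Sinclair \cite{PS}
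proved that $\beta_1^{(2)}=0$ is necessary. Superrigidity is known for
products of an infinite and a nonamenable group \cite{Popa08}, for lattices
in the analogous products of locally compact groups \cite{BTD}, for
nonamenable inner amenable groups \cite{TD}, and for groups with an
$L^2$-rigid von Neumann algebra \cite{PS}.

These criteria ask for some form of commutation, or for a rigidity property
which is already present. However, one of the most common reasons for
$\beta_1^{(2)}$ to vanish is of another kind. Gaboriau \cite{Gab02} proved
that
\begin{equation}\label{eqn:costbetti}
\beta_1^{(2)}(\Gamma)\le \cost(Z)-1
\end{equation}
for every free probability measure preserving (p.m.p.) action of an
infinite group $\Gamma$ on a space $Z$. The conjecture therefore predicts
that a nonamenable group of cost one has superrigid Bernoulli shifts. In
this paper we prove this prediction for residually finite targets, provided
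that the actions of small cost are sofic.

To state the results we need some notation; the remaining definitions are
in Section~\ref{sec:setting}. Let $(K,\kappa)$ be a standard probability
space. The \emph{Bernoulli shift} with base $(K,\kappa)$ is the action of
$\Gamma$ on $(X,\mu)=(K^\Gamma,\kappa^\Gamma)$ given by $(gx)(h)=x(hg)$.
It is \emph{nontrivial} if $\kappa$ is not a point mass. A \emph{cocycle}
is a measurable map $c:\Gamma\times X\to\Lambda$ such that
$c(gh,x)=c(g,hx)c(h,x)$ for all $g,h$ and a.e.\ $x$. We say that $c$
\emph{untwists} if there are a homomorphism $\rho:\Gamma\to\Lambda$ and a
measurable $\varphi:X\to\Lambda$ with
\begin{equation}\label{eqn:untwist}
c(g,x)=\varphi(gx)\rho(g)\varphi(x)^{-1}
\end{equation}
for all $g$ and a.e.\ $x$. Finally, define the \emph{sofic cost}
\[
\scost(\Gamma):=\inf\{\cost(Z):Z\mbox{ is a free sofic p.m.p.\ action of }\Gamma\}.
\]

\begin{thm}\label{thm:main}
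Let $\Gamma$ be a nonamenable countable group with $\scost(\Gamma)=1$, and
let $X$ be a Bernoulli shift of $\Gamma$. Then every cocycle of $X$ with
values in a countable residually finite group untwists. Furthermore, every
ergodic finite-to-one extension of $X$ is isomorphic to $X\times\Gamma/H$
for some subgroup $H$ of finite index.
\end{thm}
\noindent{\bf Remarks:} No integrability or entropy assumption is made on
the cocycle. The examples of $\BZ$ and of the free group of rank two show
that neither hypothesis on $\Gamma$ can simply be dropped. The Bernoulli
shift itself is not required to have cost one. This is a real distinction,
in view of the recent example of a group without fixed price
\cite{OpenAI}.

Theorem~\ref{thm:main} is not the full conjecture. Its hypothesis implies
$\beta_1^{(2)}(\Gamma)=0$ by \eqref{eqn:costbetti}, but our proof does not
work under that assumption alone. Nor do we claim anything for targets
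which are not residually finite.

The earlier work closest to our argument is that of Gaboriau and Seward
\cite{GS}. For a finite abelian group $L$, they bounded the Rokhlin entropy
of the Ornstein--Weiss factor $L^\Gamma/L$ by $\log|L|$ times the supremum
of the costs of the free actions of $\Gamma$. Kerr and Li \cite{KL} used
sparse connected subgraphs to bound the entropy of orbit equivalence
cocycles. We use the same principle as these papers, namely that a cocycle
can be recorded cheaply along a sparse connected graph. Their conclusions
concern entropy, whereas we use the principle to untwist the cocycle.

\medskip

Popa also asked for which groups $\Gamma$ every orbit equivalence between a
Bernoulli shift of $\Gamma$ and a Bernoulli shift of an arbitrary group
comes from a conjugacy \cite[Section 6]{Popa08}. Part (ii) of the next
theorem gives a large class of such groups. Note that in this part nothing
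is assumed about $\Lambda$.

\begin{thm}\label{thm:oe}
Let $\Gamma$ be a nonamenable countable group with $\scost(\Gamma)=1$.
Suppose that a nontrivial Bernoulli shift $X$ of $\Gamma$ is orbit
equivalent to a free p.m.p.\ action $Y$ of a countable group $\Lambda$, and
that one of the following holds.
\begin{enumerate}
\item[(i)] $\Lambda$ is residually finite, and $\Gamma$ has no nontrivial
finite normal subgroup.
\item[(ii)] $\Gamma$ is residually finite, and $Y$ is a Bernoulli shift.
\end{enumerate}
Then $\Gamma$ and $\Lambda$ are isomorphic, and the two actions are
conjugate by a map which matches the orbits in the same way as the given
orbit equivalence.
\end{thm}
\noindent{\bf Remark:} In case (ii), Bowen's theorem \cite{Bowen} then
shows that the two bases have the same entropy.

\medskip

The hypothesis on the sofic cost is often easy to check. Below, $\rk(H)$ is
the minimal number of generators of $H$.

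\begin{prop}\label{prop:examples}
A countably infinite sofic group $\Gamma$ has $\scost(\Gamma)=1$ in each of
the following cases.
\begin{enumerate}
\item[(a)] $\Gamma$ has fixed price one, that is, all its free p.m.p.\
actions have cost one.
\item[(b)] The infimum of $(\rk(H)-1)/[\Gamma:H]$ over the subgroups $H$ of
finite index is zero.
\item[(c)] $\Gamma$ has an infinite finitely generated normal subgroup $N$
such that $\Gamma/N$ is infinite and sofic.
\end{enumerate}
\end{prop}

For example, case (a) contains all amalgamated products of two amenable
groups over an infinite subgroup, see \cite{Gab00} for the cost and
\cite{ES,Pau} for soficity. Case (c) contains $N\rtimes\BZ$ for every
infinite finitely generated residually finite group $N$. As far as we know,
the conclusion of Theorem~\ref{thm:main} was not available for all the
nonamenable groups in either family, even with the target $\BZ/2\BZ$.
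Kielak \cite{Kielak} proved that an infinite finitely generated virtually
RFRS group with $\beta_1^{(2)}=0$ has a subgroup of finite index which maps
onto $\BZ$ with finitely generated kernel. Such a group satisfies (b).
Hence, for finitely generated virtually RFRS groups and residually finite
targets, superrigidity holds under exactly the conjectured hypotheses.

\medskip

The heart of the paper is an inequality about the sensitivity of cocycles
to noise, which may be useful in its own right. Let $x$ have law $\mu$, and
let $x^t$ be obtained from $x$ by resampling each coordinate independently
with probability $t$. For a cocycle $c$, put
\begin{equation}\label{eqn:dt}
d_t(g):=\BP[c(g,x)\neq c(g,x^t)].
\end{equation}
For a nonempty finite symmetric set $S\subset\Gamma$, let $r(S)$ be the
norm on $\ell^2(\Gamma)$ of the transition operator of the random walk
whose steps are uniform in $S$. By Kesten's theorem \cite{Kesten},
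$\Gamma$ is nonamenable if and only if $r(S)<1$ for some $S$.

\begin{thm}\label{thm:noise}
Suppose that $\scost(\Gamma)=1$ and $r(S)<1$. For every cocycle of a
Bernoulli shift of $\Gamma$ with values in a countable residually finite
group, and every $t\in[0,1]$,
\begin{equation}\label{eqn:noise}
\sup_{g\in\Gamma}d_t(g)\le\frac{2}{1-r(S)}\cdot\frac{1}{|S|}\sum_{s\in S}d_t(s).
\end{equation}
\end{thm}

Theorem~\ref{thm:main} follows from Theorem~\ref{thm:noise} by Popa's
malleability argument. The idea behind Theorem~\ref{thm:noise} is as
follows. Since the constant in \eqref{eqn:noise} does not depend on the
target, we may assume that the target is finite. Consider an observer from
whom a proportion $t$ of the coordinates of $x$ is hidden, and who wants to
guess $c(g,x)$ for a distant $g$. We help the observer by revealing the
cocycle between all pairs of points in a very sparse random set. Because
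the cost is one, this takes very few bits per site, and by soficity so few
bits hardly improve the guess. On the other hand, we can arrange that the
remaining uncertainty has square summable correlations. On a nonamenable
group, this forces the uncertainty at large distances to be at most a
constant times the uncertainty at distance one. So the observer can guess
well with our help, and therefore also without it.

\medskip

The paper is organized as follows. Section~\ref{sec:setting} collects
background on entropy, cost and soficity. Section~\ref{sec:info} contains
the information estimates, and Theorem~\ref{thm:noise} is proved in
Section~\ref{sec:noise}. Sections~\ref{sec:main}, \ref{sec:oe} and
\ref{sec:examples} contain the proofs of Theorem~\ref{thm:main},
Theorem~\ref{thm:oe} and Proposition~\ref{prop:examples}.

\section{The setting}\label{sec:setting}
Throughout, $\Gamma$ is countably infinite with identity $e$, and the
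identity of a target group is written $1$. All probability spaces are
standard, and products carry the product measure and the diagonal action.
Bernoulli shifts are mixing, so every infinite subgroup acts ergodically on
them. Nontrivial Bernoulli shifts are free, up to a null set.

\subsection{Some facts about entropy and nonamenability}
For a random variable $f$ with finitely many values and a $\sigma$-algebra
$\CG$, we let $H(f|\CG)$ be the conditional Shannon entropy, with natural
logarithms. The conditional mutual information is
\[
I(f;f'|\CG):=H(f|\CG)-H(f|\CG\vee\sigma(f')).
\]
We use three standard facts. First, if $\CG_n$ increases to $\CG$, then
$H(f|\CG_n)\to H(f|\CG)$ by martingale convergence. Second, if
$f_1,\ldots,f_n$ are conditionally independent given $\CG$, and $Y$ takes
finitely many values, then
\begin{equation}\label{eqn:superadd}
\sum_{i=1}^n I(f_i;Y|\CG)\le I((f_1,\ldots,f_n);Y|\CG)\le H(Y|\CG).
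\end{equation}
Third, Pinsker's inequality says that the relative entropy of a probability
measure $m$ with respect to $m_0$ is at least $2\|m-m_0\|_{TV}^2$, where
$\|m-m_0\|_{TV}=\sup_A|m(A)-m_0(A)|$.

Nonamenability will enter through the following classical fact.

\begin{lem}\label{lem:gap}
Let $\Gamma$ act on a finite measure space by measure preserving maps. Let
$\xi$ be a real function in $L^2$ such that
$k(g):=\langle\xi\circ g,\xi\rangle$ belongs to $\ell^2(\Gamma)$. Then
\[
2(1-r(S))\|\xi\|_2^2\le\frac1{|S|}\sum_{s\in S}\|\xi\circ s-\xi\|_2^2.
\]
\end{lem}
\noindent{\bf Proof.}
We may assume that $\|\xi\|_2=1$. The operator
$Mf=|S|^{-1}\sum_{s\in S}f\circ s$ is self-adjoint. Let $p_n$ be the law of
the random walk after $n$ steps. By Jensen's inequality for the spectral
measure of $\xi$, and then the Cauchy--Schwarz inequality,
\[
\langle M\xi,\xi\rangle^{2n}\le\langle M^{2n}\xi,\xi\rangle
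=\sum_g p_{2n}(g)k(g)\le r(S)^{2n}\|k\|_2.
\]
Letting $n\to\infty$ gives $\langle M\xi,\xi\rangle\le r(S)$. The right
hand side in the lemma equals $2-2\langle M\xi,\xi\rangle$.
\eop

\subsection{Cost}
Let $\Gamma$ act freely on $(Z,\nu)$, preserving the probability measure
$\nu$, and let $A\subset Z$ be measurable. A \emph{graphing} of $A$ is a
sequence $(g_j,D_j)_{j\ge1}$, where $g_j\in\Gamma$ and
$D_j\subset A\cap g_j^{-1}A$ is measurable, with the following property.
For a.e.\ $z$, the edges $\{u,g_ju\}$ with $j\ge1$ and $u\in D_j$ make
$A\cap\Gamma z$ into a connected graph. We let $\cost(A)$ be the infimum of
$\sum_j\nu(D_j)$ over all graphings of $A$. For $A=Z$ this is the cost of
the action.

The set $A$ is a \emph{complete section} if it meets a.e.\ orbit. Since the
orbits are infinite, there are complete sections of arbitrarily small
measure \cite[Lemma 6.7]{KM}. Gaboriau's induction formula
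(\cite{Gab00}, see also \cite[Theorem 21.1]{KM}) states that for every
complete section $A$,
\begin{equation}\label{eqn:induction}
\cost(A)=\cost(Z)-1+\nu(A).
\end{equation}
In particular, $\cost(Z)\ge1$.

\subsection{Sofic actions}\label{subsec:sofic}
A free p.m.p.\ action of $\Gamma$ on $(Z,\nu)$ is \emph{sofic} if the
following holds. For every measurable map $\alpha$ from $Z$ to a finite set
$\Sigma$, every finite $E\subset\Gamma$ and every $\epsilon>0$, there are a
nonempty finite set $V$ and maps $\sigma:\Gamma\to\Sym(V)$ and
$a:V\to\Sigma$ with these two properties.
\begin{enumerate}
\item All but at most $\epsilon|V|$ points $v\in V$ are \emph{good}. This
means that $\sigma_g\sigma_hv=\sigma_{gh}v$ for all $g,h\in E$, and that
the points $\sigma_gv$, $g\in E$, are distinct.
\item If $v$ is uniform in $V$ and $z$ has law $\nu$, then the laws of
$(a(\sigma_gv))_{g\in E}$ and $(\alpha(gz))_{g\in E}$ are within total
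variation distance $\epsilon$.
\end{enumerate}
Observe that if $e\in E$, then $\sigma_ev=v$ for every good $v$. We need
two results of Elek and Lippner \cite{EL}, see also P\u{a}unescu
\cite{Pau}. The first is that nontrivial Bernoulli shifts of infinite sofic
groups are sofic. The second is that a free p.m.p.\ action which is orbit
equivalent to a sofic action is sofic.

We will also use that $Z\times Z'$ is sofic whenever $Z$ is sofic and $Z'$
is either a finite transitive $\Gamma$-set or a sofic action of a quotient
of $\Gamma$. Indeed, any finite valued map on $Z\times Z'$ can be
approximated in measure by a function of $(\alpha(z),\alpha'(z'))$, with
$\alpha$ and $\alpha'$ finite valued. One then takes the product of the two
finite models, a finite $\Gamma$-set being its own model. The distinctness
in property 1 is supplied by the first factor.

\section{Information estimates}\label{sec:info}
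This section contains two estimates which pull in opposite directions.
Sparse observations reveal little about any fixed function of a Bernoulli
shift, and yet they suffice to make correlations square summable.

Let $Z$ be a free sofic action, let $J$ and $K$ be probability spaces, and
let $L$ be a finite group. Consider
\[
W:=Z\times J^\Gamma\times K^\Gamma,
\]
with points $(z,\eta,y)$ and probability measure $\BP$. We let $\CE$ be the
$\sigma$-algebra generated by $(z,\eta)$, and we think of $y$ as hidden. An
\emph{observation scheme} is a countable family of sets $D_j\in\CE$ and
measurable maps $Y_j:W\to L$ such that $Y_j=1$ outside $D_j$. Its
\emph{size} is $\sum_j\BP[D_j]$, and its $\sigma$-algebra is
\[
\CF:=\CE\vee\sigma(Y_j\circ g:\mbox{all }j\mbox{ and all }g\in\Gamma).
\]
Note that $\CF$ is $\Gamma$-invariant. The next lemma is a local version of
the fact that Bernoulli shifts have full sofic entropy \cite{Bowen}. It is
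the only step in the proof of Theorem~\ref{thm:main} which uses soficity.

\begin{lem}\label{lem:info}
Let $B\subset\Gamma$ be finite and nonempty, and let $f$ be a function of
$y|_B$ with finitely many values. For every observation scheme,
\[
H(f|\CE)-H(f|\CF)\le |B|^2\log|L|\sum_j\BP[D_j].
\]
\end{lem}
\noindent{\bf Proof.}
By martingale convergence, it is enough to consider a scheme with finitely
many indices $1\le j\le m$ and a finite set $F\subset\Gamma$, and to prove
that
\begin{equation}\label{eqn:finitewindow}
I(f;{\bf Y}|\CE)\le |B|^2\log|L|\sum_{j=1}^m\BP[D_j],
\quad\mbox{where }{\bf Y}:=(Y_j\circ g)_{j\le m,\,g\in F}.
\end{equation}
Replacing ${\bf Y}$ by another variable ${\bf Y}'$ with values in the same
finite set changes the left hand side by at most
$H({\bf Y}|{\bf Y}')+H({\bf Y}'|{\bf Y})$, which tends to zero with
$\BP[{\bf Y}\neq{\bf Y}']$. So both sides of \eqref{eqn:finitewindow} are
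continuous when the $D_j$ and $Y_j$ are approximated in measure. We may
therefore assume that there are a measurable map $\alpha$ from $Z$ to a
finite set $\Sigma$, and a finite $C\subset\Gamma$, such that $D_j$ depends
only on $(\alpha(z),\eta|_C)$ and $Y_j$ only on $(\alpha(z),\eta|_C,y|_C)$.
We write $Y_j(\alpha(z),\eta,y)$, and we choose Borel versions for which
$Y_j=1$ at every point outside $D_j$.

For a pattern $\pi\in\Sigma^F$, let
\[
\iota(\pi):=I\big(f(y);(Y_j(\pi_g,g\eta,gy))_{j\le m,\,g\in F}\,\big|\,\eta\big).
\]
Then $0\le\iota\le H(f)$, and since $z$ is independent of $(\eta,y)$,
\begin{equation}\label{eqn:iota}
I(f;{\bf Y}|\CE)=\BE\big[\iota\big((\alpha(gz))_{g\in F}\big)\big].
\end{equation}

Fix $\epsilon>0$, and take a model $(V,\sigma,a)$ as in
Section~\ref{subsec:sofic} for $E=\{e\}\cup B\cup C\cup F\cup CF$. Let
$(\bar\eta,\bar y)\in J^V\times K^V$ have the product law. For $v\in V$ and
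$h\in\Gamma$, put $\eta^v(h)=\bar\eta(\sigma_hv)$ and
$y^v(h)=\bar y(\sigma_hv)$, and define
\[
f^v:=f(y^v),\qquad Y_j^v:=Y_j(a(v),\eta^v,y^v),\qquad
\bar Y:=(Y_j^v)_{j\le m,\,v\in V}.
\]
We will bound $\sum_vI(f^v;\bar Y|\bar\eta)$ from below and from above.

Suppose that $v$ is good. Then $(\eta^v,y^v)|_E$ has the same law as
$(\eta,y)|_E$. Moreover, $\sigma_h\sigma_gv=\sigma_{hg}v$ for $h\in C$ and
$g\in F$, so that
\[
Y_j^{\sigma_gv}=Y_j(a(\sigma_gv),g\eta^v,gy^v)\quad\mbox{for }g\in F.
\]
Keeping only these entries of $\bar Y$, we get
$I(f^v;\bar Y|\bar\eta)\ge\iota((a(\sigma_gv))_{g\in F})$. By
\eqref{eqn:iota} and the two properties of the model,
\begin{equation}\label{eqn:lower}
\frac1{|V|}\sum_{v\in V}I(f^v;\bar Y|\bar\eta)\ge I(f;{\bf Y}|\CE)-2\epsilon H(f).
\end{equation}

For the upper bound, note that $f^v$ depends only on the values of $\bar y$
on $B_v:=\{\sigma_hv:h\in B\}$. If $B_v$ meets $B_{v'}$, then
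$v'=\sigma_{h'}^{-1}\sigma_hv$ for some $h,h'\in B$. There are at most
$|B|^2$ such $v'$, counting $v$ itself. A greedy colouring thus splits $V$
into at most $|B|^2$ classes, within each of which the sets $B_v$ are
disjoint. Applying \eqref{eqn:superadd} to each class gives
\begin{equation}\label{eqn:upper}
\sum_{v\in V}I(f^v;\bar Y|\bar\eta)\le|B|^2H(\bar Y|\bar\eta).
\end{equation}
Finally, $Y_j^v=1$ unless $(a(v),\eta^v)\in D_j$, and this event is
determined by $\bar\eta$. Using the two properties of the model once more,
\begin{equation}\label{eqn:entropy}
H(\bar Y|\bar\eta)\le\log|L|\sum_{j,v}\BP[(a(v),\eta^v)\in D_j]
\le|V|\log|L|\sum_{j=1}^m(\BP[D_j]+2\epsilon).
\end{equation}
We obtain \eqref{eqn:finitewindow} from \eqref{eqn:lower},
\eqref{eqn:upper} and \eqref{eqn:entropy} by letting $\epsilon\to0$.
\eop

\begin{lem}\label{lem:ltwo}
Fix $J$, $K$ and $L$. For every $\Phi\in L^2(J^\Gamma\times K^\Gamma)$ and
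$\epsilon>0$ there is a $\delta>0$ such that, for every free sofic action
$Z$ and every observation scheme of size at most $\delta$,
\[
\big\|\BE[\Phi|\CF]-\BE[\Phi|\CE]\big\|_2\le\epsilon.
\]
\end{lem}
\noindent{\bf Proof.}
Since $\CE\subset\CF$, the difference of the two conditional expectations
is an orthogonal projection. The functions $\Phi$ for which the lemma holds
(for all $\epsilon$) therefore form a closed linear subspace. Hence it is
enough to consider $\Phi=\psi(\eta)f(y)$, where $|\psi|\le1$ and $f$ is an
indicator depending on finitely many coordinates. In this case Pinsker's
inequality gives
\[
\big\|\BE[\Phi|\CF]-\BE[\Phi|\CE]\big\|_2^2
\le\big\|\BE[f|\CF]-\BE[f|\CE]\big\|_2^2
\le\tfrac12\big(H(f|\CE)-H(f|\CF)\big),
\]
and we apply Lemma~\ref{lem:info}.
\eop

The second estimate is an infinite volume form of the pinning lemma of
Montanari \cite{Mon} and Raghavendra and Tan \cite{RT}, see also
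\cite{CKPZ}. A related connection between entropy and the regular
representation was found by Hayes \cite{Hayes}.

\begin{lem}\label{lem:pin}
Let $(G_g)_{g\in\Gamma}$ be random variables with values in $L$, and let
$\CA$ be a $\sigma$-algebra on the same probability space. Let
$T=(T(g))_{g\in\Gamma}$ be i.i.d.\ uniform on $[0,1]$ and independent of
$\CA\vee\sigma(G_g:g\in\Gamma)$. Let $\CA_p$ be generated by $\CA$, by $T$,
and by the values of those $G_g$ for which $T(g)\le p$. Then for a.e.\
$p\in(0,1)$,
\[
\sum_{g\in\Gamma}I(G_e;G_g|\CA_p)<\infty.
\]
\end{lem}
\noindent{\bf Proof.}
For $Q\subset\Gamma$, let $h(Q):=H(G_e|\CA\vee\sigma(G_g:g\in Q))$. The
function $h$ is bounded and decreasing. It is measurable, because $h(Q)$ is
the limit of $h(Q\cap F)$ as the finite set $F$ increases to $\Gamma$. Put
$P_p:=\{g:T(g)\le p\}$ and $u(p):=\BE[h(P_p)]$. Conditioning on $T$, we see
that
\[
I(G_e;G_g|\CA_p)=\BE[h(P_p)-h(P_p\cup\{g\})].
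\]
For $p<p'<1$, the set $P_{p'}$ has the same law as $P_p\cup Q$, where $Q$
is independent of $P_p$ and contains each point independently with
probability $\theta=(p'-p)/(1-p)$. Let $F$ be finite. The events
$\{Q\cap F=\{g\}\}$, $g\in F$, are disjoint, and on such an event
$h(P_p\cup Q)\le h(P_p\cup\{g\})$. Since always $h(P_p\cup Q)\le h(P_p)$,
\[
u(p)-u(p')\ge\theta(1-\theta)^{|F|-1}\sum_{g\in F}I(G_e;G_g|\CA_p).
\]
The monotone function $u$ has a finite derivative at a.e.\ $p$. For such
$p$, letting $p'\downarrow p$ bounds the last sum by $(1-p)|u'(p)|$, which
does not depend on $F$.
\eop

\section{Proof of Theorem \ref{thm:noise}}\label{sec:noise}
In this section we assume that $\scost(\Gamma)=1$ and $r(S)<1$. In
Sections~\ref{subsec:obs} and \ref{subsec:copies} we fix $t\in[0,1]$ and a
cocycle $c:\Gamma\times X\to L$, where $L$ is a finite group. We first
choose what to reveal, and then estimate the uncertainty that remains. The
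proof is completed in Section~\ref{subsec:end}.

\subsection{The observations}\label{subsec:obs}
We use the space $W$ of Section~\ref{sec:info}, where $K$ is the base of
$X$ and $J=[0,1]\times\{0,1\}\times K$. We write $\eta=(T,U,x^\circ)$. The
three components are independent, $T(h)$ is uniform, $\BP[U(h)=1]=t$, and
$x^\circ(h)$ has law $\kappa$. Define
\[
x(h):=\begin{cases}x^\circ(h)&\mbox{if }U(h)=0,\\
y(h)&\mbox{if }U(h)=1.\end{cases}
\]
Then $x$ is an equivariant function of $(\eta,y)$, and it has law $\mu$. We
regard $c_g:=c(g,x)$ as a random variable on $W$. For a function $G$ on
$W$, we write $G_g:=G\circ g$.

\begin{lem}\label{lem:scheme}
For every $\delta>0$ there are a free sofic action $Z$, an observation
scheme of size less than $\delta$ with $\sigma$-algebra $\CF$, and a
measurable $G:W\to L$ such that
\begin{enumerate}
\item $b_g:=G_g\,c_g\,G_e^{-1}$ is $\CF$-measurable for every $g\in\Gamma$,
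\item $\sum_{g\in\Gamma}I(G_e;G_g|\CF)<\infty$.
\end{enumerate}
\end{lem}
\noindent{\bf Proof.}
Choose a free sofic action $(Z,\nu)$ with $\cost(Z)<1+\delta/3$, and a
complete section $A$ with $\nu(A)<\delta/3$. By \eqref{eqn:induction}, $A$
has a graphing $(g_j,D_j)_{j\ge1}$ with $\sum_j\nu(D_j)<2\delta/3$. For
$j\ge1$, let $Y_j=c(g_j,x)$ if $z\in D_j$, and $Y_j=1$ otherwise. Let $\CA$
be generated by $z$, $U$, $x^\circ$ and all the $Y_j\circ g$ with $j\ge1$
and $g\in\Gamma$. Choose a measurable $\gamma:Z\to\Gamma$ such that
$\gamma(z)z\in A$ a.e., and set
\[
G:=c(\gamma(z),x).
\]
By the cocycle identity,
\[
b_g=c(\gamma(gz)g,x)\,c(\gamma(z),x)^{-1}.
\]

The points $\gamma(z)z$ and $\gamma(gz)gz$ both belong to $A\cap\Gamma z$,
so they are joined by a path $h_0z,\ldots,h_nz$ in the graphing. There are
countably many possible paths, and so we can choose one as a measurable
function of $z$. By freeness, $h_0=\gamma(z)$ and $h_n=\gamma(gz)g$. Hence
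$b_g$ is the product, in decreasing order of $i$, of the factors
\[
c(h_{i+1},x)\,c(h_i,x)^{-1},\qquad 0\le i<n.
\]
Again by freeness, for each $i$ there is a $j$ such that either
$h_{i+1}=g_jh_i$ and $h_iz\in D_j$, or $h_i=g_jh_{i+1}$ and
$h_{i+1}z\in D_j$. In the first case the factor equals
$c(g_j,h_ix)=Y_j\circ h_i$, and in the second case it equals
$(Y_j\circ h_{i+1})^{-1}$. Thus $b_g$ is $\CA$-measurable.

The labels $T$ have not been used so far. By Lemma~\ref{lem:pin}, there is
a $p\in(0,\delta/3)$ with $\sum_gI(G_e;G_g|\CA_p)<\infty$. We add one more
observation, by letting $D_0=\{T(e)\le p\}$, $Y_0=G$ on $D_0$, and $Y_0=1$
otherwise. The scheme $(D_j,Y_j)_{j\ge0}$ has size less than $\delta$, and
its $\sigma$-algebra is $\CF=\CA_p$.
\eop

\subsection{Two conditionally independent copies}\label{subsec:copies}
Let $\CF$ and $G$ be as in Lemma~\ref{lem:scheme}. Let $\tilde\BP$ be the
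relatively independent self-joining of $\BP$ over $\CF$. That is,
$\tilde\BP$ is the law on $\tilde W:=W\times W$ of two samples which have
the same $\CF$-data and are conditionally independent given these data.
Since $\CF$ is invariant, so is $\tilde\BP$. We use primes for functions of
the second sample, and regard $\CF$ also as a $\sigma$-algebra on
$\tilde W$.

\begin{prop}\label{prop:copies}
For every $g\in\Gamma$,
\[
\tilde\BP[c_g\neq c_g']\le\frac{2}{1-r(S)}\cdot\frac1{|S|}\sum_{s\in S}\tilde\BP[c_s\neq c_s'].
\]
\end{prop}
\noindent{\bf Proof.}
By Lemma~\ref{lem:scheme} we have $b_g=b_g'$ a.s., and so
\begin{equation}\label{eqn:gauge}
G_g=b_gG_ec_g^{-1},\qquad G_g'=b_gG_e'(c_g')^{-1}.
\end{equation}
Let $\Delta_g:=G_g'G_g^{-1}$, so that $\Delta_g=\Delta_e\circ g$. By
\eqref{eqn:gauge},
\begin{equation}\label{eqn:transport}
c_g=c_g'\quad\mbox{implies}\quad\Delta_g=b_g\Delta_eb_g^{-1}.
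\end{equation}

The maps $b_g$ satisfy the cocycle identity. Therefore
\[
g(w,\ell):=(gw,\,b_g(w)\,\ell\,b_g(w)^{-1})
\]
defines an action of $\Gamma$ on $\tilde W\times L$, which preserves the
product of $\tilde\BP$ and counting measure. Let $\Pi$ be the orthogonal
projection of $L^2(\tilde W\times L)$ onto the functions which are
$\CF$-measurable for each $\ell$. This subspace is invariant, because the
$b_g$ are $\CF$-measurable. Hence $\Pi$ commutes with the action. Let
$\chi$ be the indicator of $\{(w,\ell):\Delta_e(w)=\ell\}$, and put
$\xi:=\chi-\Pi\chi$. Since $\chi\circ g$ is the indicator of
$\{\Delta_g=b_g\ell b_g^{-1}\}$, we get from \eqref{eqn:transport} that
\begin{equation}\label{eqn:energy}
\|\xi\circ s-\xi\|_2^2\le\|\chi\circ s-\chi\|_2^2\le2\,\tilde\BP[c_s\neq c_s'].
\end{equation}

Next we check that Lemma~\ref{lem:gap} applies to $\xi$. Let $m$ be the
conditional law of $(G_e,G_g)$ given $\CF$, and let $m_0$ be the product of
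its marginals. Given $\CF$, the quadruple $(G_e,G_g,G_e',G_g')$ has law
$m\times m$. Under $m_0\times m_0$, the variables $\Delta_e$ and $\Delta_g$
have the same marginals as under $m\times m$, but they are independent. Let
$R\subset L^4$ be the $\CF$-measurable set of quadruples for which
$\Delta_g=b_g\Delta_eb_g^{-1}$. Then
\[
\langle\xi\circ g,\xi\rangle
=\langle\chi\circ g,\chi\rangle-\langle\Pi(\chi\circ g),\Pi\chi\rangle
=\BE\big[(m\times m)(R)-(m_0\times m_0)(R)\big].
\]
The expected relative entropy of $m$ with respect to $m_0$ is
$I(G_e;G_g|\CF)$. So by Pinsker's inequality,
\[
\langle\xi\circ g,\xi\rangle^2\le4\,\BE\big[\|m-m_0\|_{TV}^2\big]\le2\,I(G_e;G_g|\CF),
\]
which is summable in $g$ by Lemma~\ref{lem:scheme}. Now Lemma~\ref{lem:gap}
and \eqref{eqn:energy} give
\begin{equation}\label{eqn:xiupper}
\|\xi\|_2^2\le\frac1{1-r(S)}\cdot\frac1{|S|}\sum_{s\in S}\tilde\BP[c_s\neq c_s'].
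\end{equation}

It remains to bound $\|\xi\|_2$ from below. Let $m_e$ and $q$ be the
conditional laws of $G_e$ and $\Delta_e$ given $\CF$. By the
Cauchy--Schwarz inequality,
\[
q(\ell)=\sum_{k\in L}m_e(\ell k)m_e(k)\le\sum_{k\in L}m_e(k)^2=q(1)
\]
for every $\ell\in L$. Hence $\sum_\ell q(\ell)^2\le q(1)$, and
\begin{equation}\label{eqn:xilower}
\|\xi\|_2^2=1-\BE\Big[\sum_{\ell\in L}q(\ell)^2\Big]\ge1-\BE[q(1)]=\tilde\BP[G_e\neq G_e'].
\end{equation}
By \eqref{eqn:gauge}, if $G_e=G_e'$ and $G_g=G_g'$, then $c_g=c_g'$. Since
$\tilde\BP$ is invariant, it follows that
$\tilde\BP[c_g\neq c_g']\le2\,\tilde\BP[G_e\neq G_e']$. Together with
\eqref{eqn:xiupper} and \eqref{eqn:xilower}, this proves the proposition.
\eop

\subsection{Removing the observations}\label{subsec:end}
\noindent{\bf Proof of Theorem \ref{thm:noise}.}
Assume first that the target is a finite group $L$. Two copies of $x$ which
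are conditionally independent given $\CE$ have the same joint law as
$(x,x^t)$. Therefore, for every $g$,
\[
1-d_t(g)=\sum_{\ell\in L}\big\|\BP[c_g=\ell|\CE]\big\|_2^2,
\qquad
\tilde\BP[c_g=c_g']=\sum_{\ell\in L}\big\|\BP[c_g=\ell|\CF]\big\|_2^2.
\]
Since $\CE\subset\CF$, subtracting gives
\begin{equation}\label{eqn:difference}
d_t(g)-\tilde\BP[c_g\neq c_g']
=\sum_{\ell\in L}\big\|\BP[c_g=\ell|\CF]-\BP[c_g=\ell|\CE]\big\|_2^2.
\end{equation}
In particular, $\tilde\BP[c_s\neq c_s']\le d_t(s)$ for $s\in S$.

Now fix $g\in\Gamma$ and $\epsilon>0$. The indicators of the events
$\{c_g=\ell\}$ are finitely many functions of $(\eta,y)$, and they do not
depend on the choice of $Z$. By Lemma~\ref{lem:ltwo}, there is a $\delta>0$
such that the right hand side of \eqref{eqn:difference} is at most
$\epsilon$ for every $Z$ and every scheme of size at most $\delta$. We
apply Lemma~\ref{lem:scheme} with this $\delta$. Then
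Proposition~\ref{prop:copies} gives
\[
d_t(g)\le\epsilon+\frac{2}{1-r(S)}\cdot\frac1{|S|}\sum_{s\in S}d_t(s).
\]
As $g$ and $\epsilon$ were arbitrary, \eqref{eqn:noise} holds for finite
targets.

If $\Lambda$ is countable and residually finite, choose normal subgroups
$\Lambda_1\supset\Lambda_2\supset\cdots$ of finite index with trivial
intersection. Let $d_t^{(n)}$ be defined by \eqref{eqn:dt} for the image of
$c$ in $\Lambda/\Lambda_n$. Then $d_t^{(n)}(g)$ increases to $d_t(g)$ for
every $g$. Since \eqref{eqn:noise} holds for each $d_t^{(n)}$ with the same
constant, it holds for $d_t$.
\eop

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
The next proposition is a form of Popa's malleability argument
\cite{Popa07}, see also Furman's account \cite{Furman}. For countable
targets the proof is short, and we include it.

\begin{prop}\label{prop:untwist}
Let $c$ be a cocycle of a Bernoulli shift $X$ with values in a countable
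group $\Lambda$. If $\sup_gd_{1/n}(g)<1/2$ for some integer $n\ge1$, then
$c$ untwists.
\end{prop}
\noindent{\bf Proof.}
Let $\mu_n$ be the law of $(x,x^{1/n})$. Then $(X\times X,\mu_n)$ is a
Bernoulli shift, and in particular it is ergodic. Let $\Gamma$ act on
$X\times X\times\Lambda$ by
\[
g(x,x',\lambda)=(gx,\,gx',\,c(g,x)\lambda c(g,x')^{-1}).
\]
This action preserves the product of $\mu_n$ and counting measure. If
$\chi$ is the indicator of $\{\lambda=1\}$, then
$\langle\chi\circ g,\chi\rangle=1-d_{1/n}(g)$. Let $\chi_0$ be the unique
element of minimal norm in the closed convex hull in $L^2$ of the functions
$\chi\circ g$. Then $\chi_0$ is invariant and nonnegative,
$\sum_\lambda\chi_0(x,x',\lambda)\le1$ a.e., and
$\langle\chi_0,\chi\rangle>1/2$. The set of $(x,x')$ such that
$\chi_0(x,x',\lambda)>1/2$ for some $\lambda$ is thus invariant and of
positive measure, and hence of full measure. This $\lambda$ is unique, and
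we call it $\psi(x,x')$. By invariance, $\mu_n$-a.e.,
\[
\psi(gx,gx')=c(g,x)\psi(x,x')c(g,x')^{-1}.
\]

Let $x,y\in X$ and $w\in\{1,\ldots,n\}^\Gamma$ be independent, where $x$
and $y$ have law $\mu$ and $w$ has i.i.d.\ uniform coordinates. For
$0\le i\le n$, put $x_i(h)=y(h)$ if $w(h)\le i$, and $x_i(h)=x(h)$
otherwise. Then $x_0=x$, $x_n=y$, and each pair $(x_{i-1},x_i)$ has law
$\mu_n$. So $\Psi(x,y,w):=\psi(x_0,x_1)\cdots\psi(x_{n-1},x_n)$ satisfies
\begin{equation}\label{eqn:intertwine}
\Psi(gx,gy,gw)=c(g,x)\Psi(x,y,w)c(g,y)^{-1}.
\end{equation}

We claim that a $\Lambda$-valued solution of \eqref{eqn:intertwine}, with
$w$ taken from any Bernoulli shift independently of $(x,y)$, a.s.\ does not
depend on $w$. Indeed, let $w'$ be a further independent copy of $w$. The
event $\{\Psi(x,y,w)=\Psi(x,y,w')\}$ is invariant by
\eqref{eqn:intertwine}, and it has positive probability because $\Lambda$
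is countable. By ergodicity it has probability one.

We may therefore write $\Psi(x,y)$. Now take $w\in X$ with law $\mu$. The
function $\Psi(x,w)\Psi(w,y)$ also satisfies \eqref{eqn:intertwine}, so by
the claim it is a.e.\ equal to a function $\Theta(x,y)$. By Fubini's
theorem we can fix $w_0$ such that $\Theta(x,y)=\varphi(x)\varphi_1(y)$
a.e., where $\varphi=\Psi(\cdot,w_0)$ and $\varphi_1=\Psi(w_0,\cdot)$.
Equation \eqref{eqn:intertwine} for $\Theta$ then reads
\[
\varphi(gx)^{-1}c(g,x)\varphi(x)=\varphi_1(gy)c(g,y)\varphi_1(y)^{-1}.
\]
Since $x$ and $y$ are independent, both sides are a.s.\ equal to a constant
$\rho(g)$. The cocycle identity shows that $\rho$ is a homomorphism, and so
\eqref{eqn:untwist} holds.
\eop

\noindent{\bf Proof of Theorem \ref{thm:main}.}
Choose $S$ with $r(S)<1$, and let $s\in S$ and $\epsilon>0$. Outside a set
of measure $\epsilon$, the function $c(s,\cdot)$ agrees with a function of
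the coordinates in some finite set $B$. Hence $d_t(s)\le2\epsilon+t|B|$,
and so $d_t(s)\to0$ as $t\to0$. By Theorem~\ref{thm:noise}, we have
$\sup_gd_{1/n}(g)<1/2$ for $n$ large. Proposition~\ref{prop:untwist} now
gives the first statement.

By Rokhlin's skew product theorem, an ergodic finite-to-one extension of
$X$ is isomorphic to $X\times\{1,\ldots,k\}$, with the uniform measure on
the second factor and the action $g(x,i)=(gx,c(g,x)i)$, for some cocycle
$c$ with values in $\Sym(k)$. Let $\varphi$ and $\rho$ be as in
\eqref{eqn:untwist}. The map $(x,i)\mapsto(x,\varphi(x)^{-1}i)$ turns this
action into $g(x,i)=(gx,\rho(g)i)$. By ergodicity $\rho(\Gamma)$ is
transitive, and the second statement follows.
\eop

\section{Proof of Theorem \ref{thm:oe}}\label{sec:oe}
An \emph{orbit equivalence} between free p.m.p.\ actions of $\Gamma$ on $X$
and of $\Lambda$ on $Y$ is an isomorphism of probability spaces
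$\theta:X\to Y$ with $\theta(\Gamma x)=\Lambda\theta(x)$ for a.e.\ $x$. Its
cocycle is defined by $\theta(gx)=c(g,x)\theta(x)$. The passage from
untwisting to conjugacy is standard, see \cite{Popa07}. We give the version
that we need.

\begin{lem}\label{lem:conj}
Let $X$ be a nontrivial Bernoulli shift, and let $\theta:X\to Y$ be an
orbit equivalence whose cocycle satisfies \eqref{eqn:untwist}. Assume that
$\Gamma$ has no nontrivial finite normal subgroup, or that $Y$ is mixing.
Then $\rho$ is an isomorphism, and $\theta'(x):=\varphi(x)^{-1}\theta(x)$
is an isomorphism of probability spaces with
$\theta'(gx)=\rho(g)\theta'(x)$.
\end{lem}
\noindent{\bf Proof.}
The last identity is immediate from \eqref{eqn:untwist}. Let $N$ be the
kernel of $\rho$. Points with the same image under $\theta'$ lie in the
same orbit, so by freeness the fibres of $\theta'$ are exactly the
$N$-orbits. If $N$ were infinite, it would act ergodically and $\theta'$
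would be a.e.\ constant. This is impossible since $X$ has no atoms, and so
$N$ is finite.

On each of the countably many level sets of $\varphi$, the map $\theta'$ is
injective and measure preserving. Since it is $|N|$-to-one, its image has
measure $1/|N|$. Under the first assumption, $N$ is trivial. Under the
second, the image has full measure because it is invariant under the
infinite group $\rho(\Gamma)$, and again $N$ is trivial. Thus $\theta'$ is
an isomorphism of probability spaces.

Finally, for $\lambda\in\Lambda$ and a.e.\ $x$, we have
$\lambda\theta'(x)=\theta'(x')$ for some $x'$, necessarily of the form
$gx$. By freeness $\lambda=\rho(g)$, and so $\rho$ is onto.
\eop

\noindent{\bf Proof of Theorem \ref{thm:oe}.}
Case (i) follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:conj}.

In case (ii) we reverse the roles of the two groups. The group $\Lambda$ is
nonamenable, since amenability is preserved by orbit equivalence of free
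p.m.p.\ actions. We claim that $\scost(\Lambda)=1$. Identify $Y$ with $X$
by the orbit equivalence, and define $c':\Lambda\times X\to\Gamma$ by
$\lambda x=c'(\lambda,x)x$. Let $Z$ be a free sofic action of $\Gamma$. By
Section~\ref{subsec:sofic}, the action of $\Gamma$ on $X\times Z$ is sofic.
Since $Z$ is free, every graphing of $Z$ lifts to a graphing of
$X\times Z$, and so $\cost(X\times Z)\le\cost(Z)$. The formula
\[
\lambda(x,z):=(\lambda x,\,c'(\lambda,x)z)
\]
defines a free p.m.p.\ action of $\Lambda$ on $X\times Z$ with the same
orbits as the action of $\Gamma$. This action is therefore sofic, and it
has the same cost. Taking the infimum over $Z$ proves the claim.

We now apply Theorem~\ref{thm:main} to the Bernoulli shift $Y$ of $\Lambda$
and the residually finite target $\Gamma$. It shows that $c'$ untwists.
Since $X$ is mixing, Lemma~\ref{lem:conj} applies to the inverse orbit
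equivalence, and the theorem follows.
\eop

\section{Proof of Proposition \ref{prop:examples}}\label{sec:examples}
In each case we exhibit actions of small cost. They are all free and sofic
by Section~\ref{subsec:sofic}.

\medskip
\noindent{\bf Proof of Proposition \ref{prop:examples}.}
In case (a), take $Z=[0,1]^\Gamma$.

In case (b), take $Z=[0,1]^\Gamma\times\Gamma/H$ and
$A=[0,1]^\Gamma\times\{H\}$. Any generating set of $H$, restricted to $A$,
is a graphing of $A$. So by \eqref{eqn:induction},
\[
\cost(Z)\le1+\frac{\rk(H)-1}{[\Gamma:H]},
\]
and we take the infimum over $H$.

In case (c), take $Z=[0,1]^\Gamma\times[0,1]^{\Gamma/N}$, with points
$z=(z_1,z_2)$. Fix $\delta\in(0,1)$, and let $A$ be the set where the
coordinate of $z_2$ at the identity is at most $\delta$. This set is
$N$-invariant, and it is a complete section because $\Gamma/N$ is infinite.
Enumerate $\Gamma=\{g_1,g_2,\ldots\}$ and put
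\[
D_i:=\{z\in A\cap g_i^{-1}A:z_1(e)\le2^{-i}\delta\}.
\]
We claim that the pairs $(g_i,D_i)$, together with $\rk(N)$ generators of
$N$ restricted to $A$, form a graphing of $A$. Indeed, suppose that $z$ and
$g_iz$ belong to $A$. Since $N$ is infinite, there is a.s.\ an $n\in N$
with $z_1(n)\le2^{-i}\delta$. Since $N$ is normal, $g_inz$ lies in the
$N$-orbit of $g_iz$, and in particular $nz\in D_i$. We can thus go from $z$
to $nz$ using the generators of $N$, then to $g_inz$ in one step, and then
to $g_iz$ using the generators of $N$ again.

It follows that $\cost(A)\le(\rk(N)+1)\delta$. By \eqref{eqn:induction} we
get $\cost(Z)\le1+\rk(N)\delta$, and $\delta$ was arbitrary.
\eop

\end{document}
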